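\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ca}{C^{1,\alpha}}
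\newcommand{\nr}[1]{\lVert#1\rVert}

\title{Water waves with emerging bottom at every acute contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a bounded body of ideal fluid, without surface tension, whose free surface meets a curved bottom along a moving water line. Under the Taylor sign condition, we prove a priori estimates for all contact angles in $(0,\pi/2)$, in any dimension $n$ and with vorticity. They were known for angles below $\pi/(n+1)$. In the same range we prove local existence and uniqueness, for data satisfying compatibility conditions at the water line. Smooth data always satisfy these conditions when the angle is below $\pi/(2n+7)$.
\end{abstract}

\section{Introduction}
Fix $n\geq2$ and a container $\mathcal O=\{\rho<0\}\subset\R^n$, where $\rho$ is smooth and $\nu:=\nabla\rho$ has unit length on $\mathcal M=\{\rho=0\}$. At time $t$ the fluid occupies a bounded domain $\Omega_t\subset\mathcal O$. Its boundary consists of a bottom $\cB_t\subset\mathcal M$ and a free surface $\cS_t$, which meet along the water line $\cL_t$ with an interior angle $\omega$. The velocity $v$ and the pressure $p$ obey
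\begin{equation*}\tag{E}\label{E}
 \partial_tv+v\cdot\nabla v=-\nabla p+f,\qquad\nabla\cdot v=0\qquad\text{in }\Omega_t,
\end{equation*}
\begin{equation*}\tag{BC}\label{BC}
 D_t:=\partial_t+v\cdot\nabla\ \text{ is tangent to }\textstyle\bigcup_t\{t\}\times\partial\Omega_t,\qquad p=0\ \text{ on }\cS_t.
\end{equation*}
The force $f(t,x)$ is given and smooth, and gravity waves correspond to $f=-ge_n$. With $N$ the outward unit normal, the Taylor coefficient is $a:=-\nabla_Np$ on $\cS_t$.

We are interested in the Cauchy problem. When the surface stays away from the bottom it is well understood, through the work of Wu~\cite{Wu97,Wu99}, Christodoulou and Lindblad~\cite{CL}, Lannes~\cite{La}, Lindblad~\cite{Li}, Coutand and Shkoller~\cite{CS}, Shatah and Zeng~\cite{SZ}, and Ifrim, Pineau, Tataru and Taylor~\cite{IPTT}, among others. Vertical walls can be removed by reflection. This is the route of Alazard, Burq and Zuily~\cite{ABZ} for right angles, and of Kinsey and Wu~\cite{KW} and Wu~\cite{Wu19} for corners at which $a$ vanishes.

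For a sloping bottom, the closest result is due to de Poyferr\'e~\cite{dP}. He proved a priori estimates in $H^s$ for $1+\frac n2<s<\frac12+\frac\pi{2\max\omega}$, which forces $\omega<\frac\pi{n+1}$, and he left existence open. Ming~\cite{Mi} later obtained weighted a priori estimates for acute angles in a different regime: the flow is planar and irrotational, there is no gravity, and $a$ vanishes at contact points that do not move. With surface tension and a dissipative law at the contact points, Ming and Wang proved well-posedness in two dimensions, for small angles~\cite{MW1} and then for acute ones~\cite{MW2}. Huang, Li and Wang~\cite{HLW} treat the compressible analogue. A linear theory in corner domains is developed by Lannes and Ming~\cite{LM}. For \eqref{E}--\eqref{BC} with a sloping bottom and $a$ bounded below, we know of no earlier existence theorem, and of no estimate beyond $\frac\pi{n+1}$.

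Our result is stated in terms of the flow map $X(t):\Omega\to\Omega_t$, where $\Omega=\Omega_0$. It involves a norm $\cN_K$, defined in~\eqref{eq:N}, which is built on material derivatives and controls $v$ and $\nabla p$ in $\Ca$. The other terms are also defined in Section~\ref{sec:geom}.

\begin{thm}\label{thm}
Let $n\geq2$, let $K\geq n+5$ be an integer, and let $M,a_0>0$. Let $\Omega$ be an acute domain, so that its faces are $C^{2,\alpha}$ and $0<\omega<\frac\pi2$. There are $T,C>0$, depending only on $K,\alpha,M,a_0,\rho,f$ and the geometric bounds of $\Omega$, with the following properties.
\begin{enumerate}
\item[(i)] Every solution $X\in C^{K+2}([0,T'];\Ca(\overline\Omega))$ with $\cN_K(0)\leq M$ and $a(0)\geq a_0$ satisfies
\[\cN_K(t)\leq C\qquad\text{for }t\leq\min(T,T').\]
On this interval $a\geq a_0/2$ and $\Omega_t$ remains acute.
\item[(ii)] If the data $(\Omega,v_0)$ are compatible to order $K$, with $\cN_K(0)\leq M$ and $a(0)\geq a_0$, there is a solution $X\in C^{K-n-3,1}([0,T];\Ca(\overline\Omega))$, and $\cN_K\leq C$ almost everywhere. It is the only solution in $C^{2,1}([0,T];\Ca(\overline\Omega))$. If the data are compatible to infinite order, then $X\in C^\infty([0,T];\Ca(\overline\Omega))$.
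\end{enumerate}
Moreover, smooth data with $\omega<\frac\pi{2n+7}$ are always compatible to order $n+5$, for $\alpha$ small. They therefore launch a unique local solution as soon as $a(0)>0$.
\end{thm}

Let us comment on this statement. First, the range of angles no longer depends on the dimension, and the water line and the angle are free to evolve. Nothing is assumed on the topology, and the vorticity is only measured in $C^\alpha$. The value $\pi/2$ is the natural limit for an argument based on Lipschitz velocities, since in an obtuse sector the potential flow $\nabla(r^{\pi/\omega}\cos(\pi\theta/\omega))$ has an unbounded gradient. We make no claim for $\omega\geq\pi/2$.

Second, compatibility to order $K$ is necessary for the existence of a solution in $C^{K+2}_t\Ca$. Under the Taylor condition, compatibility to infinite order is thus necessary and sufficient for a solution in $C^\infty_t\Ca$, and it is preserved by the flow. Nontrivial compatible data for pure gravity exist near every acute angle, see Subsection~\ref{sub:data}. For finite $K$, part (ii) asks more of the data than it returns.

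Last, $\cN_K$ scales like the $H^{K/2}$ norm of $v$, and $K/2\geq\frac{n+5}2$. So we gain on the angle but do not reach the low regularity threshold $s>1+\frac n2$ that \cite{dP} attains for small angles.

The restriction in \cite{dP} comes from the singularity $r^{\pi/2\omega}$ of the mixed Dirichlet--Neumann problem for the pressure. Our estimates never use that problem. We read the free boundary condition in the other direction, as giving the normal trace of $\partial_t^kX$ in terms of $\partial_t^{k+2}X$. Normal traces are then known on both faces, and the first singularity becomes $r^{\pi/\omega}$. We also never take more than one space derivative. Each pair of time derivatives is traded for integrability, until $\Ca$ is reached, and this removes the dependence of the angle on $n$.

Section~\ref{sec:geom} sets up the Lagrangian formulation and a regularized system. Section~\ref{sec:an} proves the div-curl estimates. In Section~\ref{sec:ql} we differentiate the equations in time, and in Section~\ref{sec:en} we close the energy estimate, uniformly in the regularization. Section~\ref{sec:cp} solves the Cauchy problem.

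Several ideas are borrowed. Differentiating in time at a water line comes from~\cite{dP}, and the advantage of the Neumann problem at acute corners was exploited in~\cite{MW2}. The energy is of the type introduced in~\cite{CL}, written with Alinhac's good unknown~\cite{Al}. The recursion for the divergence and curl of $\partial_t^kX$ is familiar from the study of particle trajectories~\cite{ZF}. Our regularization is an ordinary differential equation in the spirit of Ebin and Marsden~\cite{EM}, and it is a damped relative of the penalizations of incompressibility of Ebin~\cite{Eb} and Brenier~\cite{Br}. The uniqueness proof adapts the distance functional of~\cite{IPTT}.

\section{Geometry of the problem}\label{sec:geom}
\subsection{Lagrangian formulation}
\begin{defn}
Let $\Omega\subset\mathcal O$ be bounded, open and connected. Set $\cB=\partial\Omega\cap\mathcal M$, $\cS=\overline{\partial\Omega\cap\mathcal O}$ and $\cL=\cS\cap\cB$, and assume $\cS\neq\emptyset$. Suppose that finitely many $C^{2,\alpha}$ charts cover $\partial\Omega$, and that in each of them $\Omega$ is either a half-space bounded by one of $\cS,\cB$, or a quarter-space with faces $\cS$ and $\cB$. We call $\Omega$ \emph{acute} if
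\[0<\underline\omega\leq\omega\leq\overline\omega<\frac\pi2\ \text{ on }\cL,\qquad0<\alpha\leq\frac14,\qquad\alpha<\beta:=\min\Big(1,\frac\pi{\overline\omega}-2\Big).\]
Its \emph{geometric bounds} are $\underline\omega$, $\overline\omega$, the number, sizes and norms of the charts, and a positive lower bound for $-\rho/\dist(\cdot,\cB)$ on $\Omega$.
\end{defn}

Function spaces are taken on $\Omega$ unless another set is indicated. We write $(\nabla w)_{ij}=\partial_jw^i$ and $\curl w=\nabla w-\nabla w^T$. With $P=p\circ X$ and $A=-(\nabla p)\circ X$, the equations become the constraints
\begin{equation}\label{eq:con}
 \det\nabla X=1,\qquad\rho(X)|_\cB=0,\qquad(\nabla X)^TA+\nabla P=0,\qquad P|_\cS=0,
\end{equation}
together with
\begin{equation}\label{eq:newton}
 A=\partial_t^2X-f(t,X),\qquad X(0)=\Id,\qquad\partial_tX(0)=v_0.
\end{equation}
A \emph{solution} is a map $X\in C^{2,1}([0,T];\Ca)$ for which \eqref{eq:con}--\eqref{eq:newton} hold with some $P$, and such that each $X(t)$ is injective on $\overline\Omega$ and sends $\overline\Omega\setminus\cB$ into $\mathcal O$. The initial velocity is always divergence free and tangent to $\cB$.

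\begin{defn}\label{def:comp}
The data are \emph{compatible to order $m\leq\infty$} if there are curves $X^a,P^a\in C^\infty([0,1];\Ca)$, with $X^a(0)=\Id$, $\partial_tX^a(0)=v_0$ and $P^a|_\cS=0$, such that the following holds. With $A^a:=\partial_t^2X^a-f(t,X^a)$, the equations \eqref{eq:con} and their first $m$ time derivatives are satisfied at $t=0$.
\end{defn}

The coefficients $\partial_t^kX^a(0)$, $k\leq m+2$, are determined by the data through the recursion of Subsection~\ref{sub:data}. The condition says that they belong to $\Ca$.

We denote by $\nabla_X$, $\dive_X$, $\curl_X$ the Eulerian operators written in Lagrangian labels, for instance $\nabla_Xw=\nabla w(\nabla X)^{-1}$. With $\bn=(\nabla X)^{-T}N$ on $\partial\Omega$, Green's formula reads
\begin{equation}\label{eq:green}
 \int_\Omega w\cdot\nabla_X\phi+\phi\dive_Xw=\int_{\partial\Omega}\phi\,\bn\cdot w.
\end{equation}
By \eqref{eq:con},
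\begin{equation}\label{eq:normals}
 A=b\,\bn\ \text{ on }\cS,\quad b:=-\nabla_NP,\qquad\qquad\bn=|\bn|\,\nu(X)\ \text{ on }\cB,
\end{equation}
and $b(0)=a(0)$.

\subsection{A delayed system}
To construct solutions we keep \eqref{eq:con} exactly, but we let the pressure force lag behind the acceleration. For $\delta\geq0$ and a given $F(t,y)$, we replace the first equation of \eqref{eq:newton} by
\begin{equation}\label{eq:delay}
 (1+\delta\partial_t)^2A=\partial_t^2X-h,\qquad h:=f(t,X)-F.
\end{equation}
The original problem is the case $\delta=0$, $F=0$, and both will be estimated at once.

An integer subscript on $X,A,P,h,F$ denotes a time derivative, so that $X_k=\partial_t^kX=(D_t^{k-1}v)\circ X$. Put $\kappa=K-n-\frac32\geq\frac72$, and for $0\leq k\leq K$ define
\[E_k=C^\alpha\ \text{ if }k<\kappa,\qquad E_k=L^{q_k},\quad\frac1{q_k}=\frac{k-\kappa}{2n+1},\ \text{ if }k>\kappa.\]
We write $E^1=\{u\in E:\nabla u\in E\}$. The spaces $E_k$ increase with $k$, and since $\alpha\leq\frac14$ the Sobolev inequalities give
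\begin{equation}\label{eq:emb}
\begin{gathered}
 E_3=C^\alpha,\qquad E_{K-1}=L^2,\qquad E^1_{k+2}\subset E_k,\qquad L^{\frac{2n}{n-1}}\subset E_{K-2},\\
 E_K\subset(H^1)',\qquad E_K^1|_{\partial\Omega}\subset L^2(\partial\Omega).
\end{gathered}
\end{equation}
The norm in Theorem~\ref{thm} is
\begin{equation}\label{eq:N}
 \cN_K=\sum_{k=0}^{K-1}\Big(\nr{X_k}_{E_k^1}+\nr{A_k}_{E_k}\Big)+\nr{X_K}_{L^2(\partial\Omega)}.
\end{equation}

\section{Analysis on domains with an acute edge}\label{sec:an}
In this section $E$ stands for $C^\alpha$ or for $L^q$, $2\leq q<\infty$. A vector field is called \emph{tangent} if its normal component vanishes on both faces. We gather divergence and curl into
\[\cD w=(\dive w)I+\curl w,\]
which takes values in the space $\mathcal A$ spanned by $I$ and the antisymmetric matrices.

\subsection{The model wedge}
Let $W=\Gamma\times\R^{n-2}$, with variables $(x',z)$, where $\Gamma$ is a plane sector of opening $\omega\in[\underline\omega,\overline\omega]$. For $x_0\in\overline W$ set $W_r(x_0)=W\cap B(x_0,r)$. Let $\av(Z;x_0,r)$ be the quadratic mean of $|Z|$ on this set, and let $\osc(Z;x_0,r)$ be the infimum of $\av(Z-L;x_0,r)$ over constants $L$.

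A tangent field $u\in H^1(W_R(x_0))$ is a \emph{null solution} if $\int\nabla u:\nabla\varphi=0$ for all tangent $H^1$ fields $\varphi$ supported in $B(x_0,R)$. Such a field is harmonic. On each face its normal component satisfies the Dirichlet condition, and its tangential components satisfy the Neumann condition.

\begin{lem}\label{lem:decay}
If $u$ is a null solution in $W_R(x_0)$ and $r\leq R$, then
\[\osc(\nabla u;x_0,r)\leq C(r/R)^\beta\av(\nabla u;x_0,R).\]
\end{lem}
\begin{proof}
Suppose first that $x_0=0$ is on the edge. On $\Sigma=W\cap S^{n-1}$, consider the Dirichlet form on the maps of $H^1(\Sigma;\R^n)$ that satisfy the tangency condition. It has an orthonormal basis of eigenfunctions $\Phi_j$, and we write the eigenvalues as $\lambda_j(\lambda_j+n-2)$ with $\lambda_j\geq0$. The coefficients of $u$ in this basis solve Euler equations in $|x|$, whose singular solutions are excluded because $u\in H^1$. Hence
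\[u=\sum_jc_j|x|^{\lambda_j}\Phi_j(x/|x|).\]
The terms are null solutions, and their gradients are orthogonal on every $W_r(0)$. In particular no nonzero null solution is homogeneous of negative degree.

We claim that a null solution $U$, homogeneous of degree $\lambda<1+\beta$, is affine. Assume first that it does not depend on $z$. If $\lambda=0$ it is constant, so let $\lambda>0$. Its components along the edge solve the Neumann problem in $\Gamma$, and they vanish because $\lambda<\pi/\omega$. Its planar part has the form
\[U^1+iU^2=|x'|^\lambda\big(ce^{i\lambda\theta}+c'e^{-i\lambda\theta}\big).\]
The conditions at $\theta=0$ say that $c,c'$ are real. Those at $\theta=\omega$ say that $ce^{i(\lambda-1)\omega}$ and $c'e^{-i(\lambda+1)\omega}$ are real. Since $(\lambda+1)\omega<\pi$, we get $c'=0$, and $c=0$ unless $\lambda=1$.

In general, difference quotients and Caccioppoli's inequality show that $z$-derivatives of null solutions are null solutions. As $\nabla_z^2U$ has negative degree, it vanishes. Then $\nabla_zU$ is independent of $z$ and of degree less than $1$, so it is a constant with values parallel to the edge. Subtracting the null solution $z\cdot\nabla_zU$ brings us back to the previous case, and the claim follows.

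By orthogonality there is therefore an affine null solution, with gradient $L$, such that
\begin{equation}\label{eq:edge}
 \av(\nabla u-L;0,r)\leq(r/R)^\beta\av(\nabla u;0,R)\qquad\text{for all }r\leq R.
\end{equation}

Now let $x_0$ be at distance $d$ from the edge, and put $c=\sin(\underline\omega/2)$. We may assume $r\leq cR/8$. The ball $B(x_0,cd)$ meets at most one face. Reflection across that face and interior estimates for harmonic functions give
\begin{equation}\label{eq:face}
 \osc(\nabla u;x_0,r)\leq C\frac rs\av(\nabla u-L;x_0,s),\qquad r\leq s\leq\min(cd,R),
\end{equation}
whenever $L$ is the gradient of an affine null solution. If $d\geq R/8$, take $L=0$ and $s=cR/8$. Otherwise let $s=\max(r,cd)$, and apply \eqref{eq:edge} at the nearest point of the edge, with radii $s+d$ and $R/2$. This gives $\av(\nabla u-L;x_0,s)\leq C(s/R)^\beta\av(\nabla u;x_0,R)$. If $r<s$ we finish with \eqref{eq:face}.
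\end{proof}

\begin{lem}\label{lem:model}
There is a linear operator $\mathbb P$ on $\mathcal A$-valued fields, bounded on $L^2(W)$ and on $L^2(W)\cap E(W)$, such that $\nabla w=\mathbb P\cD w$ for every tangent $w\in H^1(W)$ with bounded support.
\end{lem}
\begin{proof}
Let $\mathbb P$ be the orthogonal projection of $L^2(W;\R^{n\times n})$ onto the closure of the gradients of such fields. By Poincar\'e's inequality, its range consists of gradients of tangent fields in $H^1_{\rm loc}(\overline W)$.

For tangent $w,\varphi$, one of them with bounded support, we have $\int\tr(\nabla w\nabla\varphi)=\int\dive w\dive\varphi$. Indeed this identity is invariant under linear changes of variables, so we may take $\omega=\pi/2$ and extend both fields to $\R^n$ by reflection. It follows that
\begin{equation}\label{eq:id}
 \int_W\nabla w:\nabla\varphi=\int_W\cD w:\nabla\varphi,
\end{equation}
which gives $\nabla w=\mathbb P\cD w$.

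Every constant $Z_0\in\mathcal A$ equals $\cD(Lx)$ for some linear tangent field $Lx$. To see this, combine the field $x$, the linear fields with values parallel to the edge, and the field $(N_2\cdot x)\tau_1$. Here $\tau_1$ is the direction of the first side of $\Gamma$ and $N_2$ is the normal to the second. The planar curl of the last field is $\pm\cos\omega\neq0$.

Let $Z\in L^2(W;\mathcal A)$, let $\chi_j$ be the indicator function of $W_{2^jr}(x_0)$, and write
\[Z=(Z-Z_0)\chi_0+\sum_{j=1}^J(Z-Z_0)(\chi_j-\chi_{j-1})+Z_0\chi_J+Z(1-\chi_J).\]
The image under $\mathbb P$ of the $j$th term of the sum is the gradient of a null solution in $W_{2^{j-1}r}(x_0)$. By \eqref{eq:id}, $\mathbb P(Z_0\chi_J)-L$ is the gradient of a null solution in $W_{2^Jr}(x_0)$, and its quadratic mean there is bounded independently of $J$. The last term tends to $0$ in $L^2$. Using Lemma~\ref{lem:decay} and the $L^2$ bound, and letting $J\to\infty$, we obtain
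\[\osc(\mathbb PZ;x_0,r)\leq C\sum_{j\geq0}2^{-j\beta}\av(Z-Z_0;x_0,2^jr).\]
For $Z_0=Z(x_0)$ the right side is at most $Cr^\alpha[Z]_{C^\alpha}$, because $\alpha<\beta$. Campanato's criterion gives the H\"older bound. For $Z_0=0$ we find that the sharp maximal function of $\mathbb PZ$ is dominated by the square root of the maximal function of $|Z|^2$. The Fefferman--Stein inequality, which carries over to $W$ by a linear map and even reflections, gives the $L^q$ bound for $q>2$.
\end{proof}

The same proof applies, more simply, to a half-space and to $\R^n$.

\subsection{Elliptic regularity}
The two normals are independent along $\cL$. Using their dual basis and a partition of unity, we fix fields $e_\cS,e_\cB\in\Ca(\overline\Omega)$, each having normal component $1$ on its own face and $0$ on the other.

\begin{prop}\label{prop:reg}
Let $\Omega$ be acute.
\begin{enumerate}
\item If $w\in H^1$ is tangent and $\cD w\in E$, then $w\in E^1$ and $\nr w_{E^1}\leq C(\nr{\cD w}_E+\nr w_E)$.
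\item The map $\phi\mapsto(\Delta\phi,\nabla_N\phi|_\cB,\nabla_N\phi|_\cS)$ is Fredholm of index $0$ from $C^{2,\alpha}$ to $C^\alpha\times\Ca(\cB)\times\Ca(\cS)$.
\end{enumerate}
\end{prop}
\begin{proof}
For the first point, assume to begin with that $w\in E$. Near $x_0\in\cL$, compose a chart with a linear map so that its differential at $x_0$ is an isometry. It then sends $\Omega$ to the wedge of opening $\omega(x_0)$. Cut off $w$ at scale $r$, push it forward as a vector field, and dilate to unit scale. The resulting field $\tilde w$ is tangent. Since the chart is $C^{2,\alpha}$,
\[\cD\tilde w=\mathcal R\nabla\tilde w+Z,\qquad\nr{\mathcal R}_{C^\alpha}\leq Cr,\qquad\nr Z_{L^2\cap E}\leq C_r(\nr{\cD w}_E+\nr w_E),\]
where $\mathcal R(x)$ is a linear map from matrices to $\mathcal A$. Thus $\nabla\tilde w$ is a fixed point of $G\mapsto\mathbb P(\mathcal RG+Z)$. For $r$ small this map is a contraction both of $L^2$ and of $L^2\cap E$, so $\nabla\tilde w\in E$ with the expected bound. Other points of $\overline\Omega$ are treated in the same way, and a finite covering gives the estimate. The assumption $w\in E$ is removed by applying this result finitely many times, with the increasing exponents given by Sobolev embedding.

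For the second point, the kernel consists of the constants. Data $(g,g_\cB,g_\cS)$ in the range must satisfy $\int_\Omega g=\int_\cB g_\cB+\int_\cS g_\cS$. Under this condition there is a variational solution $\phi\in H^1$. Extend $g_\cB,g_\cS$ to $\overline\Omega$. Then $w=\nabla\phi-g_\cB e_\cB-g_\cS e_\cS$ is in $L^2$, has zero normal trace, and $\cD w\in C^\alpha$.

We now use a theorem of Mitrea~\cite{Mit}: in a bounded Lipschitz domain with a uniform exterior ball condition, an $L^2$ field with divergence and curl in $L^2$ and zero normal trace belongs to $H^1$. It applies because $\Omega$ is locally the intersection of two $C^2$ domains. By the first point $w\in\Ca$, so the range has codimension one.
\end{proof}

\subsection{Div-curl problem on the moving domain}
Let $A^0\in\Ca$ be the initial value of $A$, so that $A^0=aN$ on $\cS$ with $a=a(0)\geq a_0$. We work with triples $(X,P,A)$ that satisfy \eqref{eq:con} and lie in the control neighborhood
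\begin{equation}\label{eq:H}
 \nr{X-\Id}_{\Ca}+\nr{A-A^0}_{\Ca}\leq\eta.
\end{equation}
The constants $\eta$, $C_0$, and later $\delta_0$, depend only on $\alpha$, $\rho$, $a_0$, the geometric bounds and a bound for $\nr{A^0}_{\Ca}$. \emph{They do not depend on $K$}, because the spaces $E_0,\dots,E_{K-1}$ run through a finite list that is the same for all $K$.

For $\eta$ small, $X$ is a diffeomorphism of $\overline\Omega$ onto its image. It sends $\overline\Omega\setminus\cB$ into $\mathcal O$, since $|\rho(X)-\rho|\leq C\eta\dist(\cdot,\cB)$. Both $b$ and the Taylor coefficient are at least $a_0/2$, and the angles change by $O(\eta)$. Finally $\nabla p=-A\circ X^{-1}$ is $\Ca$, so the level set $X(\cS)$ of $p$ is $C^{2,\alpha}$, and $X(\Omega)$ is acute.

\begin{prop}\label{prop:dc}
Assume \eqref{eq:con} and \eqref{eq:H} with $\eta$ small, and let $E\in\{E_0,\dots,E_{K-1}\}$. If $w,\phi,\psi\in\Ca$ satisfy $A\cdot w=\phi$ on $\cS$ and $\nu(X)\cdot w=\psi$ on $\cB$, then
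\begin{equation}\label{eq:dc}
 \nr w_{E^1}\leq C_0\big(\nr{\cD_Xw}_E+\nr{\nabla_X\phi}_E+\nr\psi_{E^1}+\nr w_E\big).
\end{equation}
In addition,
\begin{equation}\label{eq:rellich}
 \nr w_{L^2(\partial\Omega)}+\nr w_{L^{\frac{2n}{n-1}}}\leq C_0\big(\nr{\bn\cdot w}_{L^2(\partial\Omega)}+\nr{\cD_Xw}_{L^2}+\nr w_{L^2}\big).
\end{equation}
\end{prop}
\begin{proof}
Extend $1/a$ to a function in $\Ca(\overline\Omega)$. The field
\[w-a^{-1}\big(\phi+(A^0-A)\cdot w\big)e_\cS-\big(\psi+(\nu-\nu(X))\cdot w\big)e_\cB\]
is tangent, and we apply Proposition~\ref{prop:reg} to it. The differences $A^0-A$, $\nu-\nu(X)$ and $\cD-\cD_X$ contribute $C\eta\nr w_{E^1}$, which is absorbed. Poincar\'e's inequality gives $\nr\phi_{E^1}\leq C(\nr{\nabla_X\phi}_E+\nr w_{L^2(\cS)})$, and $\nr w_{L^2(\cS)}\leq\varepsilon\nr w_{H^1}+C_\varepsilon\nr w_{L^2}$. This proves \eqref{eq:dc}.

We prove \eqref{eq:rellich} in Eulerian variables on $X(\Omega)$. Choose a smooth field $\xi$ with $\xi\cdot N\geq1$ on the boundary. The divergence of $\frac12|w|^2\xi-(w\cdot\xi)w$ is $O(|w|^2+|w||\cD w|)$, and integrating it bounds the full trace of $w$. This is Rellich's identity.

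Next let $\varphi$ be a test field and $\zeta$ its Newtonian potential, so that $\varphi=\Delta\zeta=\dive\cD\zeta$. Since $|\nabla w:\cD\zeta|\leq C|\cD w||\nabla\zeta|$,
\[\Big|\int w\cdot\varphi\Big|\leq C\nr{\cD w}_{L^2}\nr{\nabla\zeta}_{L^2}+C\nr w_{L^2(\partial X(\Omega))}\nr{\nabla\zeta}_{L^2(\partial X(\Omega))}.\]
Both norms of $\nabla\zeta$ are bounded by its $W^{1,\frac{2n}{n+1}}$ norm, hence by $C\nr\varphi_{L^{2n/(n+1)}}$. Duality concludes the proof.
\end{proof}

\section{Quasi-linearization}\label{sec:ql}
In this section and the next, $(X,P,A)$ satisfies \eqref{eq:con}, \eqref{eq:delay} and \eqref{eq:H} on $[0,T]$, with $T\leq1$ and $X(0)=\Id$. We are in one of two cases. Either $\delta=0$, $F=0$ and $X\in C^{K+2}([0,T];\Ca)$. Or $0<\delta\leq\delta_0$, the triple is smooth in time with values in $\Ca$, and
\begin{equation}\label{eq:small}
 \sum_{k\leq K}\Big(\delta\nr{A_k(0)}_{\Ca}+\sup_{[0,T]}\nr{F_k}_{\Ca}\Big)\leq1.
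\end{equation}
We use a high and a low norm,
\[\cH(t)=1+\sup_{[0,t]}\big(\cN_K+\delta\nr{A_K}_{L^2}\big),\qquad\Lambda(t)=\sup_{[0,t]}\sum_{k=0}^{K-2}\Big(\nr{X_k}_{E^1_{k+1}}+\nr{A_k}_{E_{k+1}}\Big).\]
The letter $C$ denotes constants that depend on $K$, on finitely many derivatives of $f$ and $\rho$, on the same quantities as $C_0$, and increasingly on $\Lambda(T)$. They do not depend on $\delta$ or $\cH$.

\subsection{Products and delays}
\begin{lem}\label{lem:prod}
Let $j_1\geq\dots\geq j_r\geq0$ have sum $m$, and put $m_*=\max(j_1,m-2)$. If $\nr{u^i}_{E_{j_i+1}}\leq C$ for $i\geq2$, then
\[\nr{u^1\cdots u^r}_{E_{m_*}}\leq C\nr{u^1}_{E_{j_1}},\qquad\nr{u^1\cdots u^r}_{E_{m_*+1}}\leq C\nr{u^1}_{E_{j_1+1}},\]
whenever the indices do not exceed $K$.
\end{lem}
\begin{proof}
Since $\kappa>3$, H\"older's inequality gives $E_i\cdot E_j\subset E_{i+(j-3)_+}$ for $j\leq i+1$. So the factor $u^i$ raises the index by at most $(j_i-2)_+$, and $\sum_{i\geq2}(j_i-2)_+\leq(m-j_1-2)_+$.
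\end{proof}

We assign the \emph{order} $j$ to $X_j$, $\nabla X_j$ and $A_j$. Coefficients that are bounded in $C^\alpha$, such as $(\nabla X)^{-1}$ or smooth functions of $(t,X)$, have order $0$. Factors of order $j\leq K-2$ are bounded in $E_{j+1}$ by the low norm. From the lemma and the identity
\begin{equation}\label{eq:Xk}
 X_k=A_{k-2}+2\delta A_{k-1}+\delta^2A_k+h_{k-2},\qquad k\geq2,
\end{equation}
we obtain successively
\begin{equation}\label{eq:h}
 \nr{h_j}_{E^1_{j+1}}\leq C\quad(j\leq K-2),\qquad\nr{X_K}_{L^2}\leq C\cH,\qquad\nr{h_{K-1}}_{L^2}+\nr{h_K}_{L^2}\leq C\cH.
\end{equation}

Let $U_k$ denote any of $A_{k-2}$, $\delta A_{k-1}$, $\delta^2A_k$.

\begin{lem}\label{lem:delay}
Let $2\leq k\leq K$, and let $\nr\cdot$ be the norm of some $E_j$ or $E_j^1$. Then
\[\nr{U_k(t)}\leq C\Big(1+\sup_{[0,t]}\big(\nr{X_k}+\nr{h_{k-2}}\big)\Big).\]
\end{lem}
\begin{proof}
This is clear if $\delta=0$. For $\delta>0$, Duhamel's formula shows that any curve satisfies $\nr{u(t)}\leq\max(\nr{u(0)},\sup_{[0,t]}\nr{u+\delta u'})$. Apply this to $A_{k-2}+\delta A_{k-1}$ and then to $A_{k-2}$. The initial values are controlled by \eqref{eq:Xk} at $t=0$ and by \eqref{eq:small}. This bounds $A_{k-2}$ and $\delta A_{k-1}$, and \eqref{eq:Xk} then bounds $\delta^2A_k$.
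\end{proof}

Thus $\nabla U_k$ may also be counted as a factor of order $k$.

\subsection{The differentiated equations}
Introduce the good unknown $Q_k=P_k+A\cdot X_k$. Differentiating \eqref{eq:con} $k$ times gives
\begin{equation}\label{eq:k}
 A_k+\nabla_XQ_k=R_k\ \text{ in }\Omega,\qquad A\cdot X_k=Q_k\ \text{ on }\cS,\qquad\nu(X)\cdot X_k=\psi_k\ \text{ on }\cB,
\end{equation}
where, in all of $\Omega$,
\[R_k=(\nabla_XA)^TX_k-\sum_{j=1}^{k-1}\binom kj(\nabla_XX_j)^TA_{k-j},\qquad\psi_k=\nu(X)\cdot X_k-\partial_t^k\big(\rho(X)\big).\]

\begin{prop}\label{prop:low}
For $3\leq k\leq K-1$,
\[\nr{\cD_XX_k}_{E_k}+\nr{R_k}_{E_k}+\nr{\psi_k}_{E_k^1}\leq C\big(1+\nr{X_k}_{E_k}\big)+C_0\delta^2\nr{X_k}_{E_k^1}.\]
At the next order,
\begin{multline*}
 \nr{\cD_XX_K}_{L^2}+\nr{R_K}_{L^2}+\nr{\psi_K}_{H^1}\\
 \leq C\Big(1+\nr{X_K}_{L^2}+\nr{A_{K-1}}_{L^2}+\sup_{[0,t]}\nr{X_{K-1}}_{H^1}\Big)+C_0\delta^2\nr{X_K}_{H^1}.
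\end{multline*}
\end{prop}
\begin{proof}
Call a product \emph{lower} if its total order is at most $k$ and each factor has order at most $k-1$. If $k\leq K-1$, the second inequality of Lemma~\ref{lem:prod} bounds a lower product by $C$ in $E_k$. If $k=K$, it bounds it by $C$ in $E_{K-1}=L^2$, unless one factor has order $K-1$. In that case the first inequality bounds the product by the $L^2$ norm of this factor. By Lemma~\ref{lem:delay}, this is allowed by the statement.

The quantities $\psi_k$, $\nabla\psi_k$ and $R_k-(\nabla_XA)^TX_k$ are sums of lower products. So is $\dive_XX_k$, as we see by expanding $\partial_t^k\det\nabla X=0$.

For the curl, \eqref{eq:con} gives $\sum_ldA^l\wedge dX^l=0$. Differentiating $i$ times shows that $\curl_XA_i$ is a sum of products $\nabla A_{i-j}\nabla X_j$, $1\leq j\leq i$, with coefficients of order $0$. By \eqref{eq:Xk}, $\curl_XX_k$ is therefore the sum of $\curl_Xh_{k-2}$ and of terms of the form
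\[\nabla U_{k-j}\nabla X_j\quad(1\leq j\leq k-2),\qquad\delta\nabla U_2\nabla X_{k-1},\qquad\delta^2\nabla A\nabla X_k.\]
The first two kinds are lower, because $\nabla U_2$ is bounded in $C^\alpha$. The last one has binomial coefficient $1$ and gives the term with $C_0\delta^2$.
\end{proof}

\subsection{The top order}
The energy estimate will pair \eqref{eq:k} with $X_{K+1}$, which is neither divergence free nor tangent to the bottom. The defect is the linear form
\[\ell(\phi)=-\int_\Omega\phi\dive_XX_{K+1}+\int_\cB\phi\,\bn\cdot X_{K+1}.\]
We write $\nr\cdot_*$ for the norm of $(H^1(\Omega))'$.

\begin{prop}\label{prop:top}
There is a decomposition $\ell=\ell_\Omega+\ell_\cS$ with
\[\nr{\ell_\Omega}_*\leq C\cH,\qquad\nr{\partial_t\ell_\Omega}_*\leq C\big(\cH+\nr{X_{K+1}}_{L^2}\big),\qquad|\ell_\cS(\phi)|\leq C\cH\nr\phi_{L^2(\cS)}.\]
\end{prop}
\begin{proof}
We isolate the terms containing $X_K$. Since $\dive_XX_1=0$,
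\[\dive_XX_{K+1}=(K+1)\tr(\nabla_XX_1\nabla_XX_K)-J,\qquad\psi_{K+1}=-(K+1)\nabla^2\rho(X)(X_1,X_K)+J'.\]
Here $J$ is a combination of Jacobians $\det(\nabla X^1_{j_1},\dots,\nabla X^n_{j_n})$, and $J'$ is a sum of products of the $X_j$ with smooth functions of $X$. In both, the total order is $K+1$ and each factor has order at most $K-1$.

The field $\Theta=(\nabla_XX_1)X_K$ satisfies $\dive_X\Theta=\tr(\nabla_XX_1\nabla_XX_K)$. Formula \eqref{eq:green} holds for it although $X_1$ is only $\Ca$. Indeed, in Eulerian variables, Green's formula for $w\cdot\nabla v-(\dive v)w$ involves only first derivatives and passes to $C^1$ limits.

The function $\nu(X)\cdot X_1$ vanishes on $\cB$, so there $\nabla_X(\nu(X)\cdot X_1)=\mu\,\nu(X)$, with $|\mu|+|\partial_t\mu|\leq C$. Taking the scalar product with $X_K$ gives
\[\nu(X)\cdot\Theta+\nabla^2\rho(X)(X_1,X_K)=\mu\,\psi_K\qquad\text{on }\cB.\]
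Thus the two top order contributions of the bottom cancel, and $\ell=\ell_\Omega+\ell_\cS$ with
\begin{align*}
 \ell_\Omega(\phi)&=(K+1)\int_\Omega\Theta\cdot\nabla_X\phi+\int_\Omega\phi J+\int_\cB\phi\,|\bn|\big(J'-(K+1)\mu\psi_K\big),\\
 \ell_\cS(\phi)&=-(K+1)\int_\cS\phi\,\bn\cdot\Theta.
\end{align*}
The bounds for $\ell_\cS$ and for the first term of $\ell_\Omega$ follow from the boundedness of $\nabla X_1$ and $\nabla X_2$.

It remains to bound $J,\partial_tJ$ in $(H^1)'$, and $J',\partial_tJ',\psi_K,\partial_t\psi_K$ in $L^2(\cB)$. These are sums of products of total order at most $K+2$, with factors of order at most $K$. The second largest order is at most $\frac{K+2}2\leq K-2$. If no factor has order $K$, Lemma~\ref{lem:prod} bounds the product by $C\cH$, in $E_K$ for the Jacobians and in $E_K^1$ for the others, and \eqref{eq:emb} applies.

If one factor has order $K$, the others are bounded. On $\cB$ we then use $\nr{X_K}_{L^2(\partial\Omega)}\leq\cH$. In a Jacobian the cofactors are divergence free, so an integration by parts removes the derivative from $X_K$. This gives the bound $C(\nr{X_K}_{L^2}+\nr{X_K}_{L^2(\partial\Omega)})\nr\phi_{H^1}$.
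\end{proof}

\section{The energy}\label{sec:en}
We define
\[\cE=\int_\Omega|A_{K-1}|^2+\delta^2|A_K|^2+\int_\cS b\,(\bn\cdot X_K)^2,\qquad\cE_*(t)=1+\sup_{[0,t]}\cE^{1/2}.\]
Clearly $\cE_*\leq C\cH$. We begin with the converse.

\begin{prop}\label{prop:control}
If $\delta_0$ is small enough, then $\cH+\delta\nr{X_K}_{H^1}+\nr{R_K}_{L^2}\leq C\cE_*$ on $[0,T]$.
\end{prop}
\begin{proof}
Let $3\leq k\leq K-1$. By \eqref{eq:Xk} and the low norm, $\nr{X_k}_{E_k}\leq C(1+\nr{A_k}_{E_k})$. Apply \eqref{eq:dc} with $(w,\phi,\psi)=(X_k,Q_k,\psi_k)$, and use \eqref{eq:k} and Proposition~\ref{prop:low}. The term in $\delta^2$ is absorbed, and we get
\begin{equation}\label{eq:ladder}
 \nr{X_k}_{E_k^1}\leq C\big(1+\nr{A_k}_{E_k}\big).
\end{equation}
In particular $\nr{X_{K-1}}_{H^1}\leq C\cE_*$.

By \eqref{eq:Xk}, $\nr{X_K}_{L^2}\leq C\cE_*$. The same argument with $k=K$ and $E=L^2$ gives $\nr{X_K}_{H^1}\leq C(\cE_*+\nr{A_K}_{L^2})$, so that $\delta\nr{X_K}_{H^1}\leq C\cE_*$. Returning to Proposition~\ref{prop:low},
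\[\nr{\cD_XX_K}_{L^2}+\nr{R_K}_{L^2}+\nr{\psi_K}_{H^1}\leq C\cE_*.\]
The normal trace $\bn\cdot X_K$ is controlled in $L^2$ by the energy on $\cS$ and by $\psi_K$ on $\cB$. Hence \eqref{eq:rellich} and \eqref{eq:emb} give
\[\nr{X_K}_{L^2(\partial\Omega)}+\nr{X_K}_{E_{K-2}}\leq C\cE_*.\]

We now descend from $k=K-2$ to $k=3$. At each step $\nr{X_{k+2}}_{E_k}\leq C\cE_*$, by the last display if $k=K-2$, and by $E^1_{k+2}\subset E_k$ afterwards. Lemma~\ref{lem:delay} gives $\nr{A_k}_{E_k}\leq C\cE_*$, and \eqref{eq:ladder} gives $\nr{X_k}_{E_k^1}\leq C\cE_*$. The terms with $k\leq2$ are part of the low norm, since there $E_k=E_{k+1}$.
\end{proof}

\begin{prop}\label{prop:gron}
For $t\in[0,T]$,
\[\cH(t)^2\leq C\cH(0)^2+C\int_0^t\cH(t')^2\,dt'.\]
Consequently $\cH(T)\leq C\cH(0)$.
\end{prop}
\begin{proof}
We first bound the multiplier, and then differentiate the energy.

\paragraph{The multiplier.}
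We claim that
\begin{equation}\label{eq:mult}
 \nr{X_{K+1}}_{L^2}\leq C\cH.
\end{equation}
By \eqref{eq:Xk} and \eqref{eq:h}, $\nr{X_{K+1}-\delta^2A_{K+1}}_{L^2}\leq C\cH$, which settles the case $\delta=0$.

Let $\delta>0$. In $R_{K+1}$, the products $\nabla X_jA_{K+1-j}$ with $2\leq j\leq K-1$ are bounded by $C\cH$ in $L^2$, by Lemma~\ref{lem:prod}. Those with $j=1$ and $j=K$ are bounded by $C\cH/\delta$, by the definition of $\cH$ and Proposition~\ref{prop:control}. Multiplying \eqref{eq:k} at order $K+1$ by $\delta^2$ and setting $\phi=\delta^2Q_{K+1}$, we find
\[\big\lVert(I-\delta^2\nabla_XA)^TX_{K+1}+\nabla_X\phi\big\rVert_{L^2}\leq C\cH,\qquad\phi=\delta^2b\,\bn\cdot X_{K+1}\ \text{ on }\cS.\]
Pair this with $X_{K+1}$. For $\delta_0$ small, \eqref{eq:green} and Proposition~\ref{prop:top} give
\[\tfrac12\nr{X_{K+1}}_{L^2}^2+\delta^2\int_\cS b\,(\bn\cdot X_{K+1})^2\leq C\cH\big(\nr{X_{K+1}}_{L^2}+\nr\phi_{H^1}\big).\]
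Since $\nr\phi_{H^1}\leq C(\cH+\nr{X_{K+1}}_{L^2}+\delta^2\nr{\bn\cdot X_{K+1}}_{L^2(\cS)})$, this proves \eqref{eq:mult}.

\paragraph{Evolution of the energy.}
Pairing \eqref{eq:k} at order $K$ with $X_{K+1}$ yields
\[\int_\Omega A_K\cdot X_{K+1}+\int_\cS Q_K\,\bn\cdot X_{K+1}+\ell_\cS(Q_K)+\ell_\Omega(Q_K)=\int_\Omega R_K\cdot X_{K+1}=O(\cH^2).\]
By \eqref{eq:Xk}, the first term equals
\[\frac d{dt}\int_\Omega\Big(\tfrac12|A_{K-1}|^2+\tfrac{\delta^2}2|A_K|^2+A_{K-1}\cdot h_{K-1}\Big)+2\delta\nr{A_K}_{L^2}^2-\int_\Omega A_{K-1}\cdot h_K.\]
On $\cS$ we have $Q_K=b\,\bn\cdot X_K$, and $\partial_tb$, $\partial_t\bn$ are bounded. So the second term is $\frac12\frac d{dt}\int_\cS b(\bn\cdot X_K)^2+O(\cH^2)$, and the third is $O(\cH^2)$.

The function $Q_K$ is not controlled in $H^1$, so in the fourth term we integrate by parts in time. We have $Q_K=\partial_tQ_{K-1}-A_1\cdot X_{K-1}$. By \eqref{eq:k}, $\nr{Q_{K-1}}_{H^1}\leq C\cH$. By Lemma~\ref{lem:prod}, $\nr{A_1\cdot X_{K-1}}_{H^1}\leq C\cH$, because $A_1$ is bounded, $\nabla A_1$ has order $3$, and $\nr{X_{K-1}}_{E_{K-3}}\leq C\cH$. Proposition~\ref{prop:top} and \eqref{eq:mult} then give
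\[\ell_\Omega(Q_K)=\frac d{dt}\big[\ell_\Omega(Q_{K-1})\big]+O(\cH^2).\]
Altogether,
\[\frac d{dt}\Big(\frac12\cE+\mathcal I\Big)\leq C\cH^2,\qquad\mathcal I:=\int_\Omega A_{K-1}\cdot h_{K-1}+\ell_\Omega(Q_{K-1}).\]
The time derivatives of $h_{K-1}$ in $L^2$ and of $\ell_\Omega$ in $(H^1)'$ are $O(\cH)$. Therefore
\[|\mathcal I(t)|\leq C\cH(t)\Big(\cH(0)+\int_0^t\cH\Big).\]
We integrate in time, use $\cH\leq C\cE_*$, and absorb $\mathcal I$ by Young's inequality. This gives the first inequality, and Gronwall's lemma gives the second.
\end{proof}

It remains to dispense with the control neighborhood.

\begin{prop}\label{prop:boot}
Keep the hypotheses of Section~\ref{sec:ql} except \eqref{eq:H}, and assume $\cH(0)+\nr{A^0}_{\Ca}\leq M'$. There are $T_*,C_*>0$, depending only on $K,\alpha,M',a_0,\rho,f$ and the geometric bounds, such that for $t\leq\min(T,T_*)$ we have $\cH(t)+\nr{A_1(t)}_{\Ca}\leq C_*$, and \eqref{eq:H} holds with $\eta/2$.
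\end{prop}
\begin{proof}
As long as \eqref{eq:H} holds and $\Lambda\leq\Lambda(0)+1$, Proposition~\ref{prop:gron} and Lemma~\ref{lem:delay} with $k=3$ give $\cH+\nr{A_1}_{\Ca}\leq C_*$. Integrating in time,
\[\Lambda(t)\leq\Lambda(0)+C_*t,\qquad\nr{X-\Id}_{\Ca}+\nr{A-A^0}_{\Ca}\leq C_*t.\]
We take $T_*=\min(1,\eta)/(2C_*)$ and conclude by continuity.
\end{proof}

For $\delta=0$ this proves part (i) of Theorem~\ref{thm}, since $A^0=X_2(0)-f(0,\cdot)$.

\section{The Cauchy problem}\label{sec:cp}
\subsection{Solving the constraints}
Fix $\delta>0$ and introduce $Y=X-\delta^2A$. We will show that \eqref{eq:con} determines $(X,P)$ as a smooth function of $Y$, with no loss of derivatives.

We need a decomposition. Extend $u,z\in\Ca$ linearly to $\Ca$ functions supported in a fixed ball. Then $\curl(u\nabla z)$ is bilinear in $\nabla u,\nabla z$, so it belongs to $C^\alpha$. The Hodge decomposition in $\R^n$ and Schauder's estimates give
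\begin{equation}\label{eq:hodge}
 u\nabla z=\Delta^{-1}\dive\curl(u\nabla z)+\nabla\Delta^{-1}\dive(u\nabla z)=:\Pi_1(u,z)+\nabla\Pi_2(u,z),
\end{equation}
where $\Pi_1,\Pi_2$ are bounded bilinear maps into $\Ca(\overline\Omega)$. The map $\Pi_2(\cdot,z)$ is compact, because it only requires the $C^\alpha$ norm of the extension of $u$.

Let $\mathcal Z$ be the Banach space $\Ca+\nabla\Ca$ of vector fields, and let $\Ca_\cS$ be the space of $\Ca$ functions vanishing on $\cS$. By \eqref{eq:hodge}, the map
\[\mathcal F(X,P,Y)=\Big(\det\nabla X-1,\ \rho(X)|_\cB,\ \delta^{-2}(\nabla X)^T(X-Y)+\nabla P\Big)\]
is smooth from $\Ca\times\Ca_\cS\times\Ca$ to $C^\alpha\times\Ca(\cB)\times\mathcal Z$. Its zeros are the solutions of \eqref{eq:con}.

\begin{lem}\label{lem:ift}
If $\eta$ and $\delta_0$ are small and $0<\delta\leq\delta_0$, the differential of $\mathcal F$ in $(X,P)$ is invertible at every zero satisfying \eqref{eq:H}.
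\end{lem}
\begin{proof}
With $Q=\pi+A\cdot w$, this differential is
\[(w,\pi)\mapsto\big(\dive_Xw,\ \nu(X)\cdot w|_\cB,\ \delta^{-2}(\nabla Y)^Tw+\nabla Q\big).\]
On its kernel, $\delta^{-2}(I-\delta^2\nabla_XA)^Tw+\nabla_XQ=0$. Pairing with $w$ and using \eqref{eq:green} and \eqref{eq:normals} gives $\frac1{2\delta^2}\nr w_{L^2}^2+\int_\cS b(\bn\cdot w)^2\leq0$. Hence $w=0$, and then $\pi=0$.

For surjectivity, apply \eqref{eq:hodge} with $z=Y-\Id$ to write $(\nabla Y)^Tw=w+\Pi_1w+\nabla\Pi_2w$. Here $\nr{\Pi_1}\leq C_0(\eta+\delta^2)$ and $\Pi_2$ is compact. Given a right-hand side $(g,g_\cB,Z_1+\nabla Z_2)$, we look for $\phi\in C^{2,\alpha}$ and set
\[w=(I+\Pi_1)^{-1}(\nabla\phi+\delta^2Z_1),\qquad Q=Z_2-\delta^{-2}(\phi+\Pi_2w).\]
The third equation then holds. The first two, together with the condition $\pi|_\cS=0$, amount to inverting the operator
\[\mathcal T\phi=\Big(\dive_Xw_\phi,\ \nu(X)\cdot w_\phi|_\cB,\ \big(A\cdot w_\phi+\delta^{-2}(\phi+\Pi_2w_\phi)\big)|_\cS\Big),\qquad w_\phi=(I+\Pi_1)^{-1}\nabla\phi.\]
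It differs from $\phi\mapsto(\Delta\phi,\nabla_N\phi|_\cB,a\nabla_N\phi|_\cS)$ by a compact operator and by one of norm at most $C_0(\eta+\delta^2)$. By the estimate in Proposition~\ref{prop:reg}, all operators on the segment joining these two are semi-Fredholm. So $\mathcal T$ has index $0$.

If $\mathcal T\phi=0$, the injectivity proved above gives $w_\phi=0$. Then $\phi$ is constant and vanishes on $\cS$. Thus $\mathcal T$ is invertible.
\end{proof}

\subsection{Existence}
Let the data be compatible to order $K$. With the curves of Definition~\ref{def:comp}, we choose
\[F=(2\delta\partial_t+\delta^2\partial_t^2)A^a,\]
so that $(X^a,A^a)$ satisfies \eqref{eq:delay} exactly.

\paragraph{The delayed solutions.}
In the unknowns $Y$ and $V=\partial_tY-2\delta A$, equation \eqref{eq:delay} is equivalent to
\begin{equation}\label{eq:ode}
 \partial_tY=V+2\delta A,\qquad\partial_tV=A+f(t,X)-F,\qquad A=\delta^{-2}(X-Y).
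\end{equation}
Let $(Y^a,V^a)$ be associated in this way with $(X^a,A^a)$. By Lemma~\ref{lem:ift} and the implicit function theorem, the zeros of $\mathcal F$ near $(X^a,P^a,Y^a)(0)$ form a smooth graph $(X,P)=\Phi(Y)$. So \eqref{eq:ode} is a smooth ordinary differential equation in $\Ca\times\Ca$. We solve it with initial value $(Y^a,V^a)(0)$.

Compatibility means that $\mathcal F(X^a,P^a,Y^a)=O(t^{K+1})$. Hence $(X^a,P^a)=\Phi(Y^a)+O(t^{K+1})$, and $(Y^a,V^a)$ solves the differential equation up to $O(t^{K+1})$. It follows that $X-X^a$ and $A-A^a$ are $O(t^{K+1})$. In particular $X_k(0)$ and $A_k(0)$ are independent of $\delta$ for $k\leq K$. For $\delta$ small, \eqref{eq:small} therefore holds, and $\cH(0)+\nr{A^0}_{\Ca}$ is bounded in terms of $M$.

The solution extends to $[0,T_*]$. Indeed, on any interval $[0,T')$ with $T'\leq T_*$ where it exists, Proposition~\ref{prop:boot} shows that $X$ and $A$ are Lipschitz in time with values in $\Ca$. So are $P$, $Y$ and $V$. They converge as $t\to T'$, the limit is a zero of $\mathcal F$ satisfying \eqref{eq:H}, and Lemma~\ref{lem:ift} lets us continue.

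\paragraph{The limit.}
We have $\cH\leq C_*$ on $[0,T_*]$, uniformly in $\delta$. Thus $X_k$ is bounded in $\Ca$ for $k\leq K-n-2$, and in particular for $k\leq3$. Also $A$ and $A_1$ are bounded in $\Ca$, and $A_2$ is bounded in $C^\alpha$. Along a sequence $\delta\to0$, $X$ converges in $C^2([0,T_*];C^1)$, and $A$, $P$ converge in $C([0,T_*];C^1)$. The terms $\delta A_1$, $\delta^2A_2$ and $F$ tend to $0$ uniformly.

The limit therefore satisfies \eqref{eq:con}, \eqref{eq:newton} and \eqref{eq:H}, so it is a solution. By lower semicontinuity it lies in $C^{K-n-3,1}([0,T_*];\Ca)$ and $\cN_K\leq C_*$ almost everywhere. Here the trace of $X_K$ is understood as the time derivative of the trace of $X_{K-1}$.

\paragraph{Higher regularity.}
Suppose the data are compatible to infinite order. Replacing $K$ by $K+1$ shifts the spaces $E_k$ by one index, so the low norm at level $K+1$ is bounded by the high norm at level $K$. The neighborhood \eqref{eq:H} does not depend on $K$, and \eqref{eq:small} holds at any fixed level for $\delta$ small. By Proposition~\ref{prop:gron} and induction, the high norm at every level stays bounded on the same interval $[0,T_*]$ as $\delta\to0$. Hence $X\in C^\infty([0,T_*];\Ca)$.

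\subsection{Uniqueness}
\begin{prop}
Let $X$ be the solution just constructed. Any solution $X'$ with the same data coincides with $X$.
\end{prop}
\begin{proof}
It suffices to show that if the positions and velocities agree at $t_0$, they agree shortly afterwards. At $t_0$, the field $\nabla_X(P-P')=X_2'-X_2$ is divergence free and tangent to the bottom, and $P-P'$ vanishes on $\cS$. So $P=P'$ at $t_0$, and both solutions satisfy the Taylor condition for $t$ near $t_0$.

For such $t$, the set $\Omega_t\setminus\Omega'_t$ lies within $O(t-t_0)$ of $\cS_t$. Near $\cS$ we have $P\geq c\dist(\cdot,\cS)$ and $|\partial_tP|\leq C\dist(\cdot,\cS)$. Hence $p>0$ and $|D_tp|\leq Cp$ on $\Omega_t\setminus\Omega_t'$, and symmetrically for $p'$. Set $u=v-v'$ on $I_t=\Omega_t\cap\Omega'_t$, and
\[d(t)=\frac12\int_{I_t}|u|^2+\int_{\Omega_t\setminus\Omega'_t}p+\int_{\Omega'_t\setminus\Omega_t}p'.\]

The extension $\bar p$ of $p$ by zero to $\mathcal O$ is locally Lipschitz in $(t,x)$, with bounded gradient. The second term of $d$ equals $\int_{\Omega_t}p-\int_{\Omega'_t}\bar p$. Differentiating each integral along its own flow gives, for almost every $t$,
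\[\frac d{dt}\int_{\Omega_t\setminus\Omega'_t}p=\int_{\Omega_t\setminus\Omega'_t}D_tp+\int_{I_t}u\cdot\nabla p\leq Cd+\int_{I_t}u\cdot\nabla p.\]
In the same way, the derivative of the third term is at most $Cd-\int_{I_t}u\cdot\nabla p'$.

For the first term, choose a smooth field $\xi$ whose normal component is at least $1$ on $\partial\Omega_t$ and on $\partial\Omega'_t$, for $t$ near $t_0$. The Lipschitz space-time field $\frac12|u|^2(1,v+|u|\xi)$ has nonnegative outward flux through the lateral boundaries of both fluid regions. Their intersection has finite perimeter, and at almost every point of its reduced boundary its normal is that of one of the two regions~\cite[Theorem~16.3]{Ma}. Moreover
\[D_tu=-\nabla(p-p')-u\cdot\nabla v',\qquad|\dive(|u|^3\xi)|\leq C|u|^2.\]
The divergence theorem thus gives
\[\frac12\int_{I_t}|u|^2\leq\int_{t_0}^t\Big(Cd-\int_{I_{t'}}u\cdot\nabla(p-p')\Big)dt'.\]
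The pressure terms cancel in the sum, so $d(t)\leq C\int_{t_0}^td$ and $d=0$. The domains and the velocities agree, and so do the flows.
\end{proof}

This completes the proof of part (ii) of Theorem~\ref{thm}.

\subsection{Compatible data}\label{sub:data}
At $t=0$, the differentiated equations read
\[X_{k+2}=H_k-\nabla P_k,\qquad H_k=\partial_t^k\big(f(t,X)\big)-\sum_{j=1}^k\binom kj(\nabla X_j)^TA_{k-j},\qquad P_k|_\cS=0.\]
They also prescribe $\dive X_{k+2}$ as a polynomial in $\nabla X_1,\dots,\nabla X_{k+1}$, and they require $\nu\cdot X_{k+2}=\psi_{k+2}$ on $\cB$. So $P_k$ solves a mixed Dirichlet--Neumann problem whose data depend only on $X_0,\dots,X_{k+1}$. This determines the Taylor coefficients recursively.

\begin{prop}
If the faces of $\Omega$ are smooth, $v_0\in C^\infty(\overline\Omega)$ and $\overline\omega<\frac\pi{K+n+2}$, then the data are compatible to order $K$ for $\alpha$ small.
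\end{prop}
\begin{proof}
We use the regularity theorem for the mixed problem (\cite{Da}, \cite[Section~3]{dP}). It states that if $1\leq s<\frac\pi{2\overline\omega}$, the variational solution with Laplacian in $H^{s-1}$, zero trace on $\cS$ and normal derivative in $H^{s-\frac12}(\cB)$ belongs to $H^{s+1}$.

Choose $\sigma$ and $\alpha$ with $\frac{K+n+2}2+\alpha<\sigma<\frac\pi{2\overline\omega}$, and let $s_k=\sigma+1-\frac k2$. For $k\leq K+2$, the space $H^{s_k-1}$ is an algebra and $H^{s_k}\subset\Ca$. Let $k\leq K$ and assume $X_j\in H^{s_j}$ for $j\leq k+1$. Then $H_k$ and $\psi_{k+2}$ are in $H^{s_{k+2}}$, and the prescribed divergence is in $H^{s_{k+2}-1}$. Since $s_{k+2}\leq\sigma$, we get $P_k\in H^{s_{k+2}+1}$ and $X_{k+2}\in H^{s_{k+2}}$. The Taylor polynomials with these coefficients are the required curves.
\end{proof}

Taking $K=n+5$ gives the last assertion of Theorem~\ref{thm}.

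We end with examples at an arbitrary acute angle. Let $g>0$, let $\Omega$ be an acute bounded component of $\mathcal O\cap\{x_n<0\}$, and let $v_0=0$. Take $f=-ge_n+\tilde f$, where $\tilde f$ is any smooth force vanishing near $t=0$. The curves $X^a=\Id$ and $P^a=-gy_n$ show that these data are compatible to infinite order. Theorem~\ref{thm} thus applies to every motion started from this state of rest by a smooth force.

The time $T$ depends only on bounds for finitely many derivatives of $f$. We may therefore take $\tilde f$ small and supported in $0<t<T/2$. After relabeling, the state at time $T/2$ is compatible to infinite order for pure gravity. It is not at rest in general. For instance, if $\tilde f=\chi(t)(-x_2,x_1,0,\dots,0)$ with $0\leq\chi\not\equiv0$, Kelvin's formula shows that a small material circle in the $(x_1,x_2)$ directions has acquired a nonzero circulation.

\end{document}
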